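\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Quasi-Einstein structures and the rigidity of degenerate horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a degenerate horizon of a stationary, real-analytic vacuum black hole is a Killing horizon, and that the Killing vector which the quasi-Einstein equations produce on its cross-sections extends to a neighbourhood of the horizon. This holds in every dimension and for any cosmological constant. It removes the Diophantine condition from the rigidity theorem of Hollands and Ishibashi, and gives axial symmetries of non-rotating horizons as well. We also show that every compact, totally geodesic null hypersurface in an analytic vacuum spacetime with non-negative cosmological constant is a Killing horizon, whether or not its generators close. This last statement fails for negative cosmological constant.
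\end{abstract}

\maketitle

\section{Introduction}
A vacuum spacetime is a time-oriented Lorentzian manifold $(M,g)$ of dimension $n+2\geq 4$ such that
\begin{equation}\label{EE}
\Ric(g)=\lambda g
\end{equation}
for a constant $\lambda$. By a \emph{horizon} we mean a smooth, connected, embedded null hypersurface $H\subset M$ which is totally geodesic (equivalently, by Raychaudhuri's equation, non-expanding). It is \emph{degenerate} if its null generators are complete geodesics. A \emph{generator field} is a nowhere vanishing null vector field $k$ tangent to $H$. It defines a 1-form $\omega$ on $H$ by $\nabla^g_Zk=\omega(Z)k$, and $\kappa=\omega(k)$ is its surface gravity. We call $H$ a \emph{Killing horizon} if some generator field extends to a Killing vector of $g$ near $H$.

If this Killing vector has $\kappa=0$, then the metric $\gamma$ and the 1-form $X=-2\omega$ induced on a cross-section $\Sigma$ satisfy the quasi-Einstein equations
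\begin{equation}\label{QE}
R_{ab}=\tfrac12X_aX_b-\nabla_{(a}X_{b)}+\lambda\gamma_{ab}.
\end{equation}
On a closed connected manifold $\Sigma$ there is a positive function $\Gamma$, unique up to scale, such that
\begin{equation}\label{K}
K=\Gamma X+\nabla\Gamma
\end{equation}
is divergence-free. The intrinsic rigidity theorem \cite{DL,CDKL} says that \eqref{QE} then implies
\begin{equation}\label{intr}
\Lie_K\gamma=0,\qquad [K,X]=0,\qquad \Lie_K\Gamma=0.
\end{equation}
The vector $K$ vanishes identically only if $X$ is a gradient. Colling and Dunajski \cite{CD} developed this argument into a method for a range of quasi-Einstein equations: a gauge is fixed by the positive solution of a linear elliptic equation, and in that gauge an integral identity yields a symmetry. See \cite{Co,KS} for further developments of the intrinsic theorem. Here we use the method to construct symmetries of the spacetime.

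\begin{definition}\label{stat}
A horizon $H$ is \emph{stationary} if $g$ has a complete Killing vector $t$ whose flow defines a diffeomorphism $\R\times\Sigma\to H$, for some closed spacelike submanifold $\Sigma\subset H$. It is \emph{non-rotating} if $t$ is everywhere tangent to the generators, and \emph{rotating} otherwise.
\end{definition}

Hawking's rigidity theorem \cite{Ha} states that in four dimensions the horizon of an analytic stationary black hole is a Killing horizon, so that rotation forces an axial symmetry. For non-degenerate horizons this was proved in all dimensions in \cite{HIW,MI08}. The degenerate case leads to a small divisor problem. Hollands and Ishibashi \cite{HI} solved it under a Diophantine condition on the angular velocities, and left open whether that condition is a genuine restriction. A second question is whether the vector \eqref{K} comes from a symmetry of $g$. Hawking's argument says nothing about this, and gives no new symmetry at all if $H$ is non-rotating. Huang, Li and Zhu \cite{HLZ} recently extended $K$ off non-rotating degenerate horizons in their work on the four-dimensional vacuum uniqueness problem. Our main result answers both questions for all $n$ and $\lambda$.

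\begin{theorem}\label{BH}
Let $H$ be a degenerate stationary horizon in a real-analytic vacuum spacetime. Near $H$ there are commuting, linearly independent Killing vectors $\xi,\psi_1,\dots,\psi_N$, with $N\geq0$, such that
\begin{enumerate}
\item[(i)] $\xi$ restricts to a generator field with $\kappa=0$, and the $\psi_i$ have $2\pi$-periodic flows and are tangent to a cross-section $\Sigma$;
\item[(ii)] $t=\xi+\sum\Omega_i\psi_i$ for some constants $\Omega_i$;
\item[(iii)] the vector \eqref{K} defined by $\xi$ is $K=\sum c_i\psi_i|_\Sigma$ for some constants $c_i$.
\end{enumerate}
In particular $N\geq1$ unless $H$ is non-rotating and $X$ is a gradient.
\end{theorem}

For $\lambda\leq0$ gradient solutions of \eqref{QE} are trivial, which gives a statement with no hypothesis on rotation.

\begin{cor}\label{axi}
Suppose in addition that $\lambda\leq0$. Then $g$ has an axial Killing vector near $H$, or else $H$ is non-rotating, $X=0$ and $\Ric(\gamma)=\lambda\gamma$.
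\end{cor}

The vector $\xi$ is obtained in Section \ref{compact} from a result on compact horizons, a class which includes compact Cauchy horizons \cite{La,Mi}. Moncrief and Isenberg proved that an analytic compact null hypersurface in vacuum is a Killing horizon if it is ruled by closed generators, and conjectured that neither closedness nor analyticity is needed \cite{MI83,MI08}; see \cite{GM} for the history. The non-degenerate case with $\lambda=0$ was settled in \cite{PR,Pe,BR,GM}. For degenerate horizons with arbitrary generators, the strongest result we know of is the existence of a generator field with $\kappa=0$, due to Hounnonkpe and Minguzzi \cite{HM}. We remove the assumption on the generators.

\begin{theorem}\label{CH}
Let $H$ be a compact horizon in a real-analytic vacuum spacetime. Suppose that either (i) $\lambda\geq0$, or (ii) there are a generator field $V$ and a 1-form $\eta$ on $H$ with $\eta(V)=1$ and $\Lie_V\eta=0$. Then $H$ is a Killing horizon.
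\end{theorem}

Example \ref{sol} shows that some hypothesis is necessary when $\lambda<0$. Analyticity is used only in Lemma \ref{nom}. For a smooth metric our arguments solve Killing's equation to infinite order on $H$, and we make no claim about Killing vectors away from $H$ in that case.

Section \ref{eqs} sets up the Einstein equations near a horizon. In Section \ref{ext} we rescale the affine parameter transverse to $H$ by $\Gamma$. The equation for each Taylor coefficient of $\Lie_Kg$ then consists of a symmetric operator and a non-zero multiple of $\Lie_K$, and an integral identity shows that the coefficient vanishes. In Section \ref{compact} we find a quasi-Einstein structure transverse to the generators of any compact degenerate horizon. The adjoint of the equation for $\Gamma$ then replaces the small divisor problem by an elliptic one. The curvature computation is given in Appendix \ref{app}.

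\section{Einstein equations near a horizon}\label{eqs}
On a horizon in a vacuum spacetime, the degenerate induced metric $\gamma$ and the 1-form $\omega$ of any generator field $k$ satisfy (see e.g.\ \cite[Sections 3 and 4]{GM})
\begin{equation}\label{zeroth}
\Lie_k\gamma=0,\qquad \iota_k\dd\omega=0,\qquad\text{and hence}\qquad\Lie_k\omega=\dd\kappa .
\end{equation}
This section gives a condition on $k$, intrinsic to $H$, under which it extends to a Killing vector.

\subsection{Gaussian null coordinates}
Take local coordinates $(v,x^a)$ on $H$ with $k=\partial_v$. Keep them constant along the null geodesics which leave $H$ orthogonally to the level sets of $v$, and let $r$ be the affine parameter on these geodesics with $r=0$ and $g(\partial_r,k)=1$ on $H$. Given any positive function $\Gamma(x)$, put $\rho=r/\Gamma$. Then
\begin{equation}\label{metric}
g=\Gamma\,(2\,\dd v\,\dd\rho+W\dd v^2)+\gamma_{ab}(\dd x^a+U^a\dd v)(\dd x^b+U^b\dd v).
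\end{equation}
We regard $\gamma$, $U$ and $W$ as tensors in the variables $x^a$ which depend on the parameters $(v,\rho)$. Indices, traces, $\nabla$, $\Delta$ and $R_{ab}$ refer to $\gamma$. A prime denotes $\partial_\rho$, and $U'_a=\gamma_{ab}\partial_\rho U^b$. With $X_a=-2\omega_a$ we have
\begin{equation}\label{init}
U=0,\qquad W=0,\qquad U'=\Gamma X+\nabla\Gamma,\qquad W'=-2\kappa\qquad\text{at }\rho=0.
\end{equation}
Write $\gamma_j$ for the coefficient of $\rho^j$ in the Taylor series of $\gamma$, and set
\begin{equation}\label{PS}
P=2\partial_v\gamma'-\Lie_{U'}\gamma-2\Lie_U\gamma'-(W\gamma')',\qquad
S=\partial_v\gamma-\Lie_U\gamma-\tfrac12W\gamma'.
\end{equation}

\begin{lemma}\label{ricci}
If the metric \eqref{metric} satisfies \eqref{EE}, then
\begin{subequations}
\begin{align}
\tr\gamma''&=\tfrac12|\gamma'|^2,\label{E1}\\
\partial_\rho(U'_a)&=-\tfrac12(\tr\gamma')(U'_a+\nabla_a\Gamma)-\Gamma(\nabla^b\gamma'_{ab}-\nabla_a\tr\gamma'),\label{E2}\\
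P_{ab}&=2\Gamma(R_{ab}-\lambda\gamma_{ab})-2\nabla_a\nabla_b\Gamma+\Gamma^{-1}(\nabla_a\Gamma\nabla_b\Gamma-U'_aU'_b)\nonumber\\
&\qquad+2\gamma'_{c(a}S_{b)}{}^c-\tfrac12(S_{ab}\tr\gamma'+\gamma'_{ab}\tr S),\label{E3}\\
W''&=2\lambda\Gamma+\Delta\Gamma-\Gamma^{-1}(|U'|^2+U'^a\nabla_a\Gamma)+\tfrac12\tr P-\tfrac12\gamma'_{ab}S^{ab}.\label{E4}
\end{align}
\end{subequations}
\end{lemma}
These are components of the standard $2+n$ decomposition of the Ricci tensor. We derive them in Appendix \ref{app}, because the dependence on $\Gamma$ matters below.

\subsection{Killing vectors from Taylor series}
The following is a form of Nomizu's argument \cite{No}.

\begin{lemma}\label{nom}
Let $g$ be analytic and let $Z$ be a smooth vector field on a horizon $H$. Suppose that near each point of $H$ it has a smooth extension for which $\Lie_Zg$ vanishes to infinite order on $H$. Then $Z$ is the restriction of a Killing vector defined near $H$, whose germ along $H$ is unique.
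\end{lemma}
\begin{proof}
Killing vectors correspond to parallel sections $(Z,\frac12\dd Z^\flat)$ of $TM\oplus\Lambda^2T^*M$ for the Killing transport connection, which is analytic. The given extension near $p\in H$ defines a section $\sigma$ whose covariant derivative vanishes to infinite order on $H$. Parallel transport of $\sigma(p)$ along the rays of an analytic chart defines an analytic section $\sigma_0$ with the same Taylor series at $p$. The covariant derivative of $\sigma_0$ vanishes to infinite order at $p$, so $\sigma_0$ is parallel. Both sections are parallel along $H$, and therefore agree on $H$ near $p$.

If a Killing vector vanishes on an open subset of $H$, its derivative there is a 2-form of rank at most one, and so is zero. This gives uniqueness, and the local extensions therefore glue near $H$.
\end{proof}

The next result uses the induction of Moncrief and Isenberg \cite{MI83}, with boundedness in place of periodicity as in \cite{HIW,HI}.

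\begin{prop}\label{MI}
Let $H$ be a compact horizon in an analytic vacuum spacetime, and $k$ a generator field with constant surface gravity. If there is a 1-form $\alpha$ on $H$ with $\alpha(k)=1$ and $\Lie_k\alpha=0$, then $k$ extends to a Killing vector near $H$.
\end{prop}
\begin{proof}
The flow $\phi_v$ of $k$ preserves the Riemannian metric $\gamma+\alpha\otimes\alpha$. Its closure is therefore a compact Lie group $G$ which acts smoothly on $H$ and preserves $k$. Let $\iota:B\to H$ be a small $n$-disc transverse to $k$. Starting from the immersion $(v,x)\mapsto\phi_v(\iota(x))$ of $\R\times B$, construct \eqref{metric} with $\Gamma=1$. The same construction can be applied to $\phi\circ\iota$ for any $\phi\in G$, and the resulting $\gamma_j(0,x)$ is continuous in $\phi$. For $\phi=\phi_v$ it equals the original $\gamma_j(v,x)$. Hence $\gamma_j(v,x)$ is a bounded function of $v\in\R$ for each $j$ and $x$.

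We claim that for all $j\geq1$
\begin{equation}\label{ind1}
\partial_v\gamma=O(\rho^j),\qquad\partial_vU=O(\rho^{j+1}),\qquad\partial_vW=O(\rho^{j+1}).
\end{equation}
The case $j=1$ follows from \eqref{zeroth} and \eqref{init}. Assume \eqref{ind1} for some $j$. Then $S=O(\rho)$ and $\partial_vS=O(\rho^j)$, so \eqref{E3} gives $\partial_vP=O(\rho^j)$. By \eqref{PS}, the vanishing of the coefficient of $\rho^{j-1}$ in $\partial_vP$ reads
\[
\partial_v^2\gamma_j+j\kappa\,\partial_v\gamma_j=0 .
\]
Bounded solutions on $\R$ are constant, so $\partial_v\gamma=O(\rho^{j+1})$. Now \eqref{E2} gives $\partial_vU''=O(\rho^j)$ and \eqref{E4} gives $\partial_vW''=O(\rho^j)$. This proves \eqref{ind1} for $j+1$. Thus $\Lie_{\partial_v}g$ vanishes to infinite order on $H$, and Lemma \ref{nom} applies.
\end{proof}

\section{Extension of the intrinsic Killing vector}\label{ext}
In this section $H=\R\times\Sigma$ with $\Sigma$ closed, and $k=\partial_v$ is the restriction of a Killing vector with $\kappa=0$. The tensors in \eqref{metric} are then independent of $v$, and \eqref{E3} with $\Gamma=1$ and $\rho=0$ is \eqref{QE}. We assume that the level sets of $v$ satisfy
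\begin{equation}\label{gauge}
\tr\partial_r\gamma=\text{const}\qquad\text{on }H.
\end{equation}
Gauge conditions of this kind appear in \cite{ABL,LL}. We will arrange \eqref{gauge} in the proof of Theorem \ref{BH}.

\subsection{Tensor identity}
Take the function $\Gamma$ in \eqref{metric} to be the one in \eqref{K}. By \eqref{init},
\begin{equation}\label{lead}
U=\rho K+O(\rho^2),\qquad W=A\rho^2+O(\rho^3)
\end{equation}
for a function $A$ on $\Sigma$. Extend $K$ as $K^a(x)\partial_a$, and consider the condition
\begin{equation}\label{ind2}
\Lie_K\gamma=O(\rho^j),\qquad\Lie_KU=O(\rho^{j+1}),\qquad\Lie_KW=O(\rho^{j+1}).
\end{equation}
It holds for $j=1$ by \eqref{intr} and \eqref{lead}. For symmetric 2-tensors $p,h$ on $(\Sigma,\gamma_0)$ write $(\dv h)_a=\nabla^bh_{ab}$ and define
\begin{align*}
Q_j(p,h)=\int_\Sigma\Big[&\Gamma\big(\nabla^cp^{ab}\nabla_ch_{ab}-2\nabla^cp^{ab}\nabla_ah_{bc}+2\langle\dv p,\dv h\rangle\big)\\
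&+2p(K,\dv h)+2h(K,\dv p)+\big(j(j+1)A-2\lambda\Gamma\big)\langle p,h\rangle\Big]\,\mathrm{vol}_{\gamma_0}.
\end{align*}
This bilinear form is symmetric in $p$ and $h$.

\begin{lemma}\label{identity}
Suppose that \eqref{ind2} holds for some $j\geq1$, and write
\[
\Lie_K\gamma=\rho^jh+O(\rho^{j+1}),\qquad\Lie_KU'=\rho^jZ+O(\rho^{j+1}).
\]
Then $\Lie_KW=O(\rho^{j+2})$, the vector $Z$ is given by
\begin{equation}\label{Z}
Z_a=-h_{ab}K^b-\Gamma(\dv h)_a,
\end{equation}
and for every symmetric 2-tensor $p$ on $\Sigma$
\begin{equation}\label{weak}
(2j+1)\int_\Sigma\langle p,\Lie_Kh\rangle\,\mathrm{vol}_{\gamma_0}+Q_j(p,h)=0.
\end{equation}
\end{lemma}
\begin{proof}
The equations of Lemma \ref{ricci} are covariant under diffeomorphisms of $\Sigma$, and $\Lie_K\Gamma=0$. Applying $\Lie_K$ to them therefore amounts to linearising in the direction $(\Lie_K\gamma,\Lie_KU,\Lie_KW)$.

Since $K$ is a Killing vector of $\gamma_0$, we have $S=O(\rho^2)$. Moreover $\Lie_KS=O(\rho^{j+1})$ and $\Lie_KP=O(\rho^j)$ by \eqref{lead} and \eqref{ind2}. The Lie derivative of every term containing a product of $\gamma'$ and $S$ is thus $O(\rho^{j+1})$. Equation \eqref{E4} gives $\Lie_KW''=O(\rho^j)$, so $\Lie_KW=O(\rho^{j+2})$. Using this in \eqref{PS}, we find
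\begin{equation}\label{LP}
\Lie_KP=-\rho^j\big(\Lie_Z\gamma_0+(2j+1)\Lie_Kh+j(j+1)Ah\big)+O(\rho^{j+1}).
\end{equation}

Next we show that $h$ is trace-free. For $j\geq2$ this is the coefficient of $\rho^{j-2}$ in the Lie derivative of \eqref{E1}. For $j=1$, condition \eqref{gauge} says that $\tr\gamma_1$ is a constant multiple of $\Gamma$, and so $\tr h=\Lie_K\tr\gamma_1=0$. The coefficient of $\rho^{j-1}$ in the Lie derivative of \eqref{E2} is now $j$ times \eqref{Z}.

Let $C_{cab}=\frac12(\nabla_ah_{bc}+\nabla_bh_{ac}-\nabla_ch_{ab})$. As $\tr h=0$, the variations of $R_{ab}$ and $\nabla_a\nabla_b\Gamma$ in the direction $h$ are $\nabla^cC_{cab}$ and $-C_{cab}\nabla^c\Gamma$. By \eqref{Z}, the leading coefficient in the Lie derivative of the 1-form $U'_a$ is $-\Gamma(\dv h)_a$. Hence \eqref{E3} gives
\[
\Lie_KP_{ab}=\rho^j\big(2\nabla^c(\Gamma C_{cab})-2\lambda\Gamma h_{ab}+2K_{(a}(\dv h)_{b)}\big)+O(\rho^{j+1}).
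\]
Compare this with \eqref{LP} and eliminate $Z$. The result is
\begin{align*}
0={}&(2j+1)\Lie_Kh_{ab}+2\nabla^c(\Gamma C_{cab})-2\nabla_{(a}\big(\Gamma(\dv h)_{b)}\big)\\
&+2K_{(a}(\dv h)_{b)}-2\nabla_{(a}\big(h_{b)c}K^c\big)+\big(j(j+1)A-2\lambda\Gamma\big)h_{ab}.
\end{align*}
Contracting with $p^{ab}$ and integrating by parts yields \eqref{weak}.
\end{proof}

A related self-adjointness property was found by Durkee and Reall \cite{DR} for curvature perturbations of near-horizon geometries with rotational symmetries.

\subsection{Inheritance to all orders}
We test the equation against the Lie derivative of its solution, as is done for a scalar equation in \cite[Lemma 3.4]{CD}.

\begin{prop}\label{Kext}
The tensors $\Lie_K\gamma$, $\Lie_KU$ and $\Lie_KW$ vanish to infinite order at $\rho=0$.
\end{prop}
\begin{proof}
Assume \eqref{ind2} for some $j\geq1$. Lemma \ref{identity} gives $\Lie_KW=O(\rho^{j+2})$, and in particular $\Lie_KA=0$. The flow of $K$ therefore preserves $Q_j$. Since $Q_j$ is symmetric, this implies $Q_j(\Lie_Kh,h)=0$. With $p=\Lie_Kh$, the identity \eqref{weak} becomes
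\[
(2j+1)\int_\Sigma|\Lie_Kh|^2\,\mathrm{vol}_{\gamma_0}=0 .
\]
But $h=\Lie_K\gamma_j$, so $\int|h|^2=-\int\langle\gamma_j,\Lie_Kh\rangle=0$. Thus $h=0$, and $Z=0$ by \eqref{Z}. This is \eqref{ind2} for $j+1$.
\end{proof}

\section{Rigidity of compact horizons}\label{compact}
Let $H$ be a compact horizon. We look for a pair $(k,\alpha)$ to which Proposition \ref{MI} applies, starting from two known results.

The first is that $H$ has a smooth generator field with constant surface gravity, which is zero exactly when $H$ is degenerate. See \cite{BR,GM} for the non-degenerate case and \cite{HM} for the degenerate case.

The second is the theorem of Dom\'inguez \cite{Do} that a Riemannian foliation of a closed manifold has a bundle-like metric with basic mean curvature form. Here a covariant tensor on $H$ is \emph{horizontal} if it vanishes whenever one argument is tangent to the generators. It is \emph{basic} if in addition its Lie derivative along generator fields vanishes. Basic tensors are thus pulled back from the local spaces of generators. The metric $\gamma$ is basic by \eqref{zeroth}, so the generators form a Riemannian foliation. Let $V$ be the unit generator field of the metric given by \cite{Do}, and $\eta$ its dual 1-form. Then
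\begin{equation}\label{tense}
\eta(V)=1,\qquad \mu:=\Lie_V\eta\ \text{ is basic}.
\end{equation}

\subsection{Averaging along the generators}
Fix any pair $(V,\eta)$ satisfying \eqref{tense}. The flow $\phi_\tau$ of $V$ preserves the $\gamma$-norms of horizontal tensors. It satisfies $\phi_\tau^*\eta=\eta+\tau\mu$, so it also preserves the density $|\eta\wedge\mathrm{vol}_\gamma|$. The 2-form $F=\dd\eta-\eta\wedge\mu$ is horizontal and $\phi_\tau^*F=F+\tau\,\dd\mu$. Since this is bounded in $\tau$, the form $\mu$ is closed.

Let $\nabla^H$ be the connection induced on $H$. On horizontal tensors it is the pull-back of the Levi-Civita connection $\nabla$ of the local spaces of generators. For horizontal $T$ we define the horizontal tensor
\[
DT=\nabla^HT-\eta\otimes\Lie_VT,
\]
which equals $\nabla T$ if $T$ is basic. Since $\phi_\tau^*$ commutes with $\nabla^H$ on horizontal tensors,
\begin{equation}\label{comm}
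D\phi_\tau^*T=\phi_\tau^*DT+\tau\mu\otimes\frac{\dd}{\dd\tau}\phi_\tau^*T,\qquad
\Lie_VDT=D\Lie_VT-\mu\otimes\Lie_VT .
\end{equation}
Denote by $\overline T$ the $L^2$-orthogonal projection of $T$ onto the $\phi_\tau$-invariant horizontal tensors. This is the basic projection of foliation theory, and we include a proof of the properties we need.

\begin{lemma}\label{avg}
If $T$ is smooth and horizontal, then $\overline T$ is smooth and basic, $\overline{DT}=\nabla\overline T$ and $\overline{\Lie_VT}=0$. The projection commutes with products and contractions with basic tensors, and takes positive functions to positive functions.
\end{lemma}
\begin{proof}
For $b\in C_c^\infty(\R)$ and $s\geq1$ put $I^b_sT=\int b(\tau)\,\phi_{s\tau}^*T\,\dd\tau$. By the mean ergodic theorem $I_s^bT\to(\int b)\,\overline T$ in $L^2$ as $s\to\infty$. Integration by parts and \eqref{comm} give
\[
DI^b_sT=I^b_sDT-I_s^{\partial_\tau(\tau b)}(\mu\otimes T),\qquad
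\Lie_VI^b_sT=I_s^b\Lie_VT=-s^{-1}I_s^{\partial_\tau b}T .
\]
By iteration all derivatives of $I^b_sT$ are bounded uniformly in $s$, so the convergence is in $C^\infty$. Take $b\geq0$ with $\int b=1$. Since $\int\partial_\tau(\tau b)=0$, all the claims follow in the limit.
\end{proof}

\subsection{Transverse quasi-Einstein structure}
In this subsection and the next, $H$ is degenerate. Let $k$ be a generator field with $\kappa=0$, and choose its sign so that $V=wk$ with $w>0$. Multiplying $k$ by the basic function $\overline w$ preserves the condition $\kappa=0$, so we may normalise
\begin{equation}\label{norm}
V=wk,\qquad\overline w=1 .
\end{equation}
The 1-form $X=-2\omega$ of $k$ is basic by \eqref{zeroth}. Let $\chi$ be the horizontal tensor which agrees on $\ker\eta$ with the symmetric part of $w\nabla^H\eta$. From now on indices label horizontal tensors.

\begin{lemma}\label{trans}
The following identity holds on $H$:
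\begin{equation}\label{master}
\Lie_V\chi_{ab}+(D-\mu)_{(a}(D-\mu)_{b)}w-X_{(a}(D-\mu)_{b)}w=\tfrac12wE_{ab},
\end{equation}
where $E_{ab}=R_{ab}-\frac12X_aX_b+\nabla_{(a}X_{b)}-\lambda\gamma_{ab}$. Moreover, the basic 1-form $Y=X+2\mu$ satisfies
\begin{equation}\label{QEY}
R_{ab}=\tfrac12Y_aY_b-\nabla_{(a}Y_{b)}+\lambda\gamma_{ab}.
\end{equation}
\end{lemma}
\begin{proof}
Use local coordinates \eqref{metric} with $k=\partial_v$ and $\Gamma=1$. At $\rho=0$, equation \eqref{E3} reads $\partial_v\gamma'=E$, and the Christoffel symbols of \eqref{metric} give
\[
\nabla^H\dd v=\tfrac12\big(\gamma'+X\otimes\dd v+\dd v\otimes X\big).
\]
Substitute $\dd v=w\eta+Dv$, restrict to $\ker\eta$ and symmetrise. This yields
\begin{equation}\label{star}
\tfrac12\gamma'_{ab}=\chi_{ab}+D_{(a}D_{b)}v-X_{(a}D_{b)}v .
\end{equation}
Now apply $\Lie_V$. Since $\Lie_V\gamma'=w\,\partial_v\gamma'$ and $Vv=w$, the second formula in \eqref{comm} gives \eqref{master}.

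Every term in \eqref{master} is globally defined. Apart from the first term, the identity is linear in $w$ with basic coefficients. By Lemma \ref{avg} and \eqref{norm}, its average is
\[
-\nabla_{(a}\mu_{b)}+\mu_a\mu_b+X_{(a}\mu_{b)}=\tfrac12E_{ab},
\]
which is \eqref{QEY}.
\end{proof}

\subsection{Choice of frame}
Consider the operator
\begin{equation}\label{L}
Lf=D^aD_af-Y^aD_af+V(Vf),\qquad f\in C^\infty(H).
\end{equation}
It has the form $\hat\Delta-\hat Y$, where $\hat\Delta$ is the Laplacian of $\gamma+\eta\otimes\eta$ and $\hat Y$ is a vector field. By the maximum principle its kernel consists of the constants. The adjoint equation is $\hat\Delta\Psi+\dv(\Psi\hat Y)=0$, the equation which defines $\Gamma$ in \eqref{K}. For any vector field on a closed connected manifold its solutions are the multiples of a single positive function $\Psi$ \cite{DL,CD}. Therefore, for every smooth $q$, the equation
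\begin{equation}\label{fred}
Lf=q-c,\qquad c=\int_H\Psi q\Big/\!\int_H\Psi,
\end{equation}
has a smooth solution. Lemma \ref{avg} shows that $L$ commutes with averaging, so $f$ can be taken to be basic when $q$ is basic.

\begin{prop}\label{taut}
If $\lambda\geq0$, the pair $(V,\eta)$ in \eqref{tense} can be chosen so that $\mu=0$.
\end{prop}
\begin{proof}
By \eqref{fred} there is a basic function $f$ such that the closed basic form $\nu=\mu+\dd f$ has $\nabla^a\nu_a-Y^a\nu_a$ constant. Bochner's formula on the local spaces of generators, together with \eqref{QEY}, gives
\[
\tfrac12L|\nu|^2=|\nabla\nu|^2+(R_{ab}+\nabla_aY_b)\nu^a\nu^b=|\nabla\nu|^2+\tfrac12(Y^a\nu_a)^2+\lambda|\nu|^2 .
\]
Integrating against $\Psi$ shows that $\nabla\nu=0$. The change $(V,\eta)\mapsto(e^fV,e^{-f}\eta)$ replaces $\mu$ by $\nu$, so we may assume that $\nabla\mu=0$. Let $Z$ be the section of $\ker\eta$ which is $\gamma$-dual to $\mu$. Its divergence with respect to $|\eta\wedge\mathrm{vol}_\gamma|$ is
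\[
\nabla^a\mu_a+\dd\eta(Z,V)=-|\mu|^2 .
\]
This integrates to zero over $H$, and so $\mu=0$.
\end{proof}

It remains to solve $Vf=w-1$. For a stationary horizon this is the equation which required the Diophantine condition in \cite{HI}. In that paper a companion equation, for the surface gravity, was solved by an elliptic argument. The identity \eqref{master} makes such an argument available here too.

\begin{prop}\label{coh}
Suppose that $\mu=0$ and that $k$ is normalised by \eqref{norm}. Let $f$ be a smooth solution of
\begin{equation}\label{feq}
Lf=Vw-\tr\chi-c,
\end{equation}
with the constant $c$ as in \eqref{fred}. Then $Vf=w-1$, and $\alpha=\eta+\dd f$ satisfies $\alpha(k)=1$ and $\Lie_k\alpha=0$.
\end{prop}
\begin{proof}
Since $\mu=0$ we have $Y=X$, and $E=0$ by \eqref{QEY}. The trace of \eqref{master} becomes
\[
Lw=V(Vw-\tr\chi).
\]
By \eqref{comm} the vector field $V$ commutes with $L$. Applying $V$ to \eqref{feq} therefore gives $L(w-Vf)=0$. Hence $w-Vf$ is constant, and averaging shows that the constant is $1$. Finally $\alpha(V)=w$, so $\alpha(k)=1$ and $\Lie_k\alpha=w^{-1}\iota_V\dd\eta=0$.
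\end{proof}

\subsection{Rigidity results}
The theorems of the Introduction follow by combining these propositions.

\begin{proof}[Proof of Theorem \ref{CH}]
If $H$ is non-degenerate, take $k$ with constant $\kappa\neq0$. By \eqref{zeroth}, Proposition \ref{MI} applies with $\alpha=\omega/\kappa$. If $H$ is degenerate, there is a pair $(V,\eta)$ with $\mu=0$, by Proposition \ref{taut} in case (i) and by assumption in case (ii). Normalise $k$ with respect to this pair. Proposition \ref{coh} then provides the 1-form required in Proposition \ref{MI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BH}]
We first compactify the horizon, as in \cite{FRW,MI08}. The geodesics tangent to a $t$-invariant transverse vector field along $H$ define an equivariant local diffeomorphism $H\times(-\varepsilon,\varepsilon)\to M$. Pull back $g$ and divide by the time-one flow of $t$. This gives an analytic vacuum spacetime with a compact degenerate horizon $H/\Z$, on which $t$ generates a circle action.

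Let $u$ be the $\R$-coordinate in Definition \ref{stat}, let $\eta=\dd u$, and let $V$ be the generator field with $\eta(V)=1$. Both are invariant under the circle, and $\mu=0$. The field $k=V/w$ has zero surface gravity exactly when $V\log w$ equals the surface gravity of $V$. Averaging $\log w$ over the circle, we may assume that $k$ is invariant, and the normalisation \eqref{norm} preserves this. Equation \eqref{feq} is then invariant, so we can average $f$ as well. By Propositions \ref{coh} and \ref{MI}, the field $k$ extends to a Killing vector. Lifting it back, we obtain a Killing vector $\xi$ near $H$.

The function $v=u+f$ on $H$ satisfies $k(v)=t(v)=1$. Its zero set is a graph over the original cross-section, and we now call it $\Sigma$. The flow of the complete field $k$ identifies $H$ with $\R\times\Sigma$. Since $Dv=Df$ and $V(Vf)=Vw$, the trace of \eqref{star} and \eqref{feq} give
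\[
\tfrac12\tr\partial_r\gamma=\tr\chi+Lf-Vw=-c .
\]
Thus \eqref{gauge} holds and Proposition \ref{Kext} applies.

Let $G$ be the compact group of isometries of $(\Sigma,\gamma_0)$ which preserve all Taylor coefficients of $\gamma$, $U$ and $W$ in the coordinates $(v,r,x^a)$. By Proposition \ref{Kext} and $\Lie_K\Gamma=0$, its Lie algebra contains $K$. The Killing vector $t-\xi$ preserves $H$, $k$ and $v|_H$, and hence the construction of these coordinates. It therefore has the form $s^a(x)\partial_a$, with $s$ in the Lie algebra of $G$. The group $G$ preserves $X$, hence $\Gamma$ and $K$, so $[s,K]=0$. The flows of $s$ and $K$ thus generate a dense subgroup of a torus $T^N\subset G$.

By Lemma \ref{nom}, the $2\pi$-periodic generators of $T^N$, viewed as vector fields on $\R\times\Sigma$, extend to Killing vectors $\psi_i$ near $H$. The commutation relations and (ii) hold on $H$, and so near $H$ by the uniqueness in that lemma. Statement (iii) holds by construction. The time-$2\pi$ flow of $\psi_i$ is an isometry near $H$ which fixes $H$ pointwise. A Lorentz transformation fixing a null hyperplane pointwise is the identity, so this isometry is the identity near $H$.
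\end{proof}

\begin{proof}[Proof of Corollary \ref{axi}]
If $N=0$, then $t=\xi$ and $X=-\dd\log\Gamma$. On a closed manifold every gradient solution of \eqref{QE} with $\lambda\leq0$ has $X=0$; see \cite{KK} or \cite[Proposition 2.4]{CD}.
\end{proof}

\subsection{Examples}
For $\lambda=0$, compact degenerate horizons with non-closed generators arise from extremal Kerr, by dividing by a translation along $\xi$ composed with an irrational rotation. For $\lambda>0$ the same construction applies to the Nariai metric $2\,\dd v\,\dd\rho+\rho^2\dd v^2+g_{S^2}$, where $\{\rho=0\}$ becomes a degenerate compact Cauchy horizon. For $\lambda<0$ the conclusion of Theorem \ref{CH} can fail.

\begin{example}\label{sol}
The product metric
\[
g=2\,\dd v\,\dd\rho-\rho^2\dd v^2+\frac{\dd x^2+\dd y^2}{y^2},\qquad y>0,
\]
satisfies $\Ric(g)=-g$. Let $a=\frac12(3+\sqrt5)$. The map $(v,x)\mapsto(a^{-1}v,ax)$ is conjugate to an element of $SL(2,\Z)$, so it preserves a lattice in the $(v,x)$-plane. The lattice translations and
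\[
(v,\rho,x,y)\mapsto(a^{-1}v,a\rho,ax,ay)
\]
generate a group of isometries which preserves the time orientation and acts freely and properly discontinuously. In the quotient, $\{\rho=0\}$ is a compact degenerate horizon. Its generators form the non-isometric Riemannian flow of Carri\`ere \cite{Ca}.

A local Killing vector of $g$ is a sum of Killing vectors of the two factors. If it is tangent to the generators, it equals $p(v)\partial_v$ on $\{\rho=0\}$. The lattice projects densely to the $v$-axis, so lattice invariance makes $p$ constant. Invariance under the scaling then gives $p=0$. Hence this horizon is not a Killing horizon.
\end{example}

\appendix
\section{Details of proofs in Section \ref{eqs}}\label{app}

\begin{proof}[Proof of Lemma \ref{ricci}]
The normal bundle of the surfaces of constant $(v,\rho)$ is spanned by $e_v=\partial_v-U^a\partial_a$ and $e_\rho=\partial_\rho$, with $[e_v,e_\rho]=U'$. We raise the indices $A,B\in\{v,\rho\}$ with its metric $q=\Gamma(2\,\dd v\,\dd\rho+W\dd v^2)$. Define
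\[
\Theta_{Aab}=g(\nabla^g_ae_A,\partial_b),\qquad J_{aAB}=g(\nabla^g_ae_A,e_B).
\]
Koszul's formula gives
\begin{gather*}
2\Theta_v=\partial_v\gamma-\Lie_U\gamma,\qquad2\Theta_\rho=\gamma',\\
J_{a\rho\rho}=0,\qquad2J_{a\rho v}=\nabla_a\Gamma+U'_a,\qquad2J_{av\rho}=\nabla_a\Gamma-U'_a,\\
\nabla^g_{e_\rho}e_\rho=0,\qquad\nabla^g_{e_v}e_\rho=\tfrac12W'e_\rho-J^a{}_{v\rho}\partial_a .
\end{gather*}
The level sets of $v$ are null hypersurfaces with affine generator $e_\rho$, second fundamental form $\frac12\gamma'$ and rotation form $\zeta_a=\Gamma^{-1}J_{a\rho v}$. Their Raychaudhuri and Damour equations (see e.g.\ \cite{GJ}) are
\begin{align*}
\Ric(e_\rho,e_\rho)&=-\tfrac12(\tr\gamma')'-\tfrac14|\gamma'|^2,\\
\Ric(e_\rho,\partial_a)&=\partial_\rho\zeta_a+\tfrac12(\tr\gamma')\zeta_a+\tfrac12(\nabla^b\gamma'_{ab}-\nabla_a\tr\gamma').
\end{align*}
Both left-hand sides vanish, which gives \eqref{E1} and \eqref{E2}.

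Let $R^g(Z_1,Z_2)=[\nabla^g_{Z_1},\nabla^g_{Z_2}]-\nabla^g_{[Z_1,Z_2]}$. Denote by $\mathcal G_{ab}$ and $\mathcal M_{ab}$ the traces of $Z\mapsto R^g(Z,\partial_a)\partial_b$ over the tangent and normal directions. The Gauss equation, and the definition of $R^g(e_A,\partial_a)\partial_b$, give
\begin{align*}
\mathcal G_{ab}&=R_{ab}-(\tr\Theta_A)\Theta^A_{ab}+\Theta_{Aac}\Theta^{Ac}{}_b,\\
\mathcal M_{ab}&=-\Gamma^{-1}\big[(\partial_v-\Lie_U)(\Gamma\Theta^v)+\partial_\rho(\Gamma\Theta^\rho)\big]_{ab}+\Theta_{Aac}\Theta^{Ac}{}_b-\nabla_a(J_{bA}{}^A)-J_{aA}{}^BJ_{bB}{}^A .
\end{align*}
Here $2\Gamma\Theta^v=\gamma'$ and $2\Gamma\Theta^\rho=\partial_v\gamma-\Lie_U\gamma-W\gamma'$, so the square bracket equals $\frac12P$. Also
\[
4\Gamma\,\Theta_A\otimes\Theta^A=\gamma'\otimes S+S\otimes\gamma'.
\]
The matrices $J_{aA}{}^B$ are triangular, with diagonal entries $(\nabla_a\Gamma\pm U'_a)/2\Gamma$. Therefore
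\begin{align*}
2\Gamma\mathcal G_{ab}&=2\Gamma R_{ab}-\tfrac12(S_{ab}\tr\gamma'+\gamma'_{ab}\tr S)+\gamma'_{c(a}S_{b)}{}^c,\\
2\Gamma\mathcal M_{ab}&=-P_{ab}+\gamma'_{c(a}S_{b)}{}^c-2\nabla_a\nabla_b\Gamma+\Gamma^{-1}(\nabla_a\Gamma\nabla_b\Gamma-U'_aU'_b),
\end{align*}
and the equation $\mathcal G+\mathcal M=\lambda\gamma$ is \eqref{E3}.

Finally, $R^g(e_v,e_\rho)e_\rho=-\nabla^g_{e_\rho}\nabla^g_{e_v}e_\rho-\nabla^g_{U'}e_\rho$. The sectional curvature $\sigma$ of the normal plane thus satisfies
\begin{align*}
-\Gamma^2\sigma=g(R^g(e_v,e_\rho)e_\rho,e_v)&=-\tfrac12\Gamma W''+(J^a{}_{v\rho}-U'^a)J_{a\rho v}\\
&=-\tfrac12\Gamma W''+\tfrac14|\nabla\Gamma|^2-\tfrac12U'^a\nabla_a\Gamma-\tfrac34|U'|^2 .
\end{align*}
The normal trace of \eqref{EE} is $\tr\mathcal M+2\sigma=2\lambda$, which is \eqref{E4}.
\end{proof}

\end{document}
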